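\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\on}{\operatorname}
\newcommand{\BA}{\mathbb A}
\newcommand{\BF}{\mathbb F}
\newcommand{\BG}{\mathbb G}
\newcommand{\BP}{\mathbb P}
\newcommand{\Fq}{{\mathbb F}_q}
\newcommand{\CD}{\mathcal D}
\newcommand{\CF}{\mathcal F}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\Res}{\on{Res}}
\newcommand{\Cr}{\on{Cr}}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\pD}{{}^{\mathrm p}\!D^{\leq 0}}

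\begin{document}

\title[Short Kloosterman sums to arbitrary moduli]{On short Kloosterman sums to arbitrary moduli\\ and exponent pairs over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study short exponential sums over $\Fq[t]$. Our main result is that Hooley's Hypothesis $R^*$ holds for \emph{every} modulus, with an $\eps$ that tends to $0$ as the characteristic grows; previously this was known for squarefree moduli. We also prove, in the same sense, an analogue of the exponent pair conjecture.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

\ssec{The setting: Hooley's Hypothesis $R^*$}

This paper concerns the function field form of a conjecture of Hooley on incomplete Kloosterman sums. We begin by explaining what the conjecture says, and how much of it has been known.

\sssec{}

Let $a,b,c$ be integers with $c>0$, and let $I$ be an interval containing at most $c$ integers. Hypothesis $R^*$ predicts that
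\begin{equation} \label{e:Hooley}
\sum_{x\in I,\ (x,c)=1} \exp\Bigl(2\pi i\,\frac{a\bar x+bx}{c}\Bigr)\ \ll_\eps\ |I|^{1/2}\, c^{\eps}\,(a,c)^{1/2},
\end{equation}
where $\bar x$ is the inverse of $x$ modulo $c$. Hooley introduced it in order to study the Brun--Titchmarsh inequality \cite{Ho1} (without the linear term) and the largest prime factor of $n^3+2$ \cite{Ho2}.

\medskip

Over $\mathbb Z$ the hypothesis is open. For $(a,c)=1$, completing the sum gives the bound $c^{1/2+\eps}$, which says nothing when $|I|<c^{1/2}$. Shorter sums can be treated when $c$ factors well \cite{HB} or is powerful \cite{Ko}, but the savings are far from \eqref{e:Hooley}.

\sssec{} \label{sss:variants}

Applications call for two variants. In the first, one inserts the Jacobi symbol $(\frac xc)$ and obtains short Sali\'e sums, see \cite{FI,Ba}; the application to the large sieve in \cite{Ba} assumes the hypothesis for all moduli. In the second, $\bar x$ is replaced by $\bar x^2$ and the modulus is a \emph{square}; this is the form used by Fouvry \cite{Fo} for the Pell equation.

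\sssec{}

Sawin and Shusterman \cite{SS2} proved the analogue of \eqref{e:Hooley} over $\Fq[t]$, for $q$ large in terms of $\eps$ and for \emph{squarefree} $c$. In fact, they treat a wide class of trace functions to squarefree moduli.

\medskip

The restriction on $c$ is built into their argument, which expresses the summand through sheaves on the affine line, one for each root of $c$. For a modulus such as $t^n$ there is no expression of this kind. The goal of this paper is to remove the restriction.

\ssec{What do we prove?}

\sssec{}

Let $p$ be the characteristic of $\Fq$, and fix a non-trivial additive character $\psi$ of $\Fq$. For $f\in \Fq(\!(t^{-1})\!)$ set
$$|f|=q^{\deg f} \quad\text{and}\quad \be(f)=\psi([t^{-1}]f),$$
where $[t^{-1}]f$ is the coefficient of $t^{-1}$. Let $P_m$ be the space of polynomials of degree $<m$. An \emph{interval} is a set $I=x_0+P_m\subset \Fq[t]$; it has $|I|=q^m$ elements.

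\medskip

Fix integers $k,r\geq 1$ with $p\nmid rk(k+1)$. Let $c\in\Fq[t]$ be monic of degree $n\geq 1$, let $a,b\in \Fq[t]$, and let $\chi$ be a Dirichlet character modulo $c$ with $\chi^r=1$. For an interval $I=x_0+P_m$ with $1\leq m\leq n$, consider
$$S:=\sum_{x\in I,\ (x,c)=1}\chi(x)\,\be\Bigl(\frac{a\bar x^k+bx}{c}\Bigr).$$

Denote by $c^\flat$ the product of those prime powers $\varpi^e$ exactly dividing $c$ for which
$$(k+1)(e-1)\geq p.$$

Our main result reads:

\begin{thm} \label{t:main}
If $(a,c)=1$, then
$$|S|\leq 3\,(rk+3)^{3n}\, q^{1/2}\,|I|^{1/2}\cdot\min\Bigl(|c^\flat|^{\frac{2k+1}{2p}},\ |I|^{\frac{k}{2k+2}}\Bigr).$$
\end{thm}

\begin{cor}[Hypothesis $R^*$] \label{c:main}
Let $\eps\geq \frac{2k+1}{2p}+\frac{3\log(rk+3)}{\log q}$. Then for all $c,a,b,\chi$ and $I$ as above,
$$|S|\leq 3\,q^{1/2}\,|I|^{1/2}\,|c|^{\eps}\,|(a,c)|^{1/2}.$$
\end{cor}

\sssec{}

Thus, given $\eps>0$, the analogue of \eqref{e:Hooley} holds for all moduli over every finite field of large enough characteristic. The same is true for the two variants in Sect.~\ref{sss:variants}, which correspond to $r=2$ and to $k=2$.

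\medskip

The theorem also has content in small characteristic. Take $k=1$, let $p$ be \emph{any} odd prime, and let $q$ be large in terms of $\eps$. For $(a,c)=1$ we obtain:

\begin{itemize}
\item the bound $|I|^{1/2}|c|^\eps$ whenever no prime divides $c$ more than $\frac{p+1}{2}$ times, and in particular for all cube-free $c$;
\item the bound $|I|^{3/4}|c|^\eps$ for all $c$.
\end{itemize}

\begin{rem}
Let us say what is \emph{not} proved. As in \cite{SS2}, a fixed field does not give us every $\eps$. In addition, for moduli with very high prime powers we need $p$, and not only $q$, to be large in order to approach the exponent $\frac12$. We do not know whether this is necessary.
\end{rem}

\sssec{}

Our second result is the counterpart of Theorem~\ref{t:main} at the infinite place. Recall that van der Corput's theory deals with real phases $F$ on $[N,2N]$ for which $F'$ is close, together with its derivatives, to a constant multiple of $x^{-\theta}$, where $\theta>0$. If $|F'|\asymp L\geq 1$, the \emph{exponent pair conjecture} predicts that
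$$\sum_{x\in I}\exp(2\pi i F(x))\ll N^{1/2}(LN)^\eps$$
for all intervals $I\subset [N,2N]$, see \cite{GK} and \cite[Chapter 3]{Mo}.

\sssec{} \label{sss:model}

Here is the translation to $\Fq[t]$. Set $u=t^{-1}$, and write a monic polynomial of degree $m\geq 1$ as
$$x=t^m(1+y),\qquad y=v_1u+\dots+v_mu^m.$$

Let $\theta=\theta_1/\theta_2$, where $\theta_1,\theta_2$ are positive integers and $p\nmid\theta_2$. Set $H=\max(\theta_1,\theta_2)$. By a \emph{model phase} of exponent $\theta$ we mean a function
$$F(x)=t^{d-1}f(u,y),\qquad d>m,\quad f\in\Fq[\![u,y]\!],$$
such that
$$\frac{\partial f}{\partial y}(0,y)=\lambda\cdot(1+y)^{-\theta}\quad\text{for some }\lambda\in\Fq^\times.$$

No condition is imposed on the terms of $f$ divisible by $u$; they play the role of the error allowed in the classical definition. Examples are $A/x^k$ with $p\nmid k$, and $A\sqrt{x/t^m}$ with $p$ odd, for any sufficiently large $A\in\Fq(\!(u)\!)$.

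\begin{thm} \label{t:pairs}
For a model phase $F$ and any interval $I$ consisting of monic polynomials of degree $m$,
$$\Bigl|\sum_{x\in I}\be(F(x))\Bigr|\leq \binom{2d+m}{m}\, q^{\frac m2+\frac{Hd}{2p}}.$$
\end{thm}

Here $N=q^m$ and $L=|F'|=q^{d-1-m}$. So the right-hand side is at most
$$N^{1/2}(qLN)^\eps,\qquad \eps=\frac{H}{2p}+\frac{\log 8}{\log q}.$$
This is the conjectured bound, for $p$ large in terms of $\theta$ and $\eps$.

\ssec{Method of proof: the coordinate $t$ starts to move}

\sssec{}

The frame of the proof of Theorem~\ref{t:main} is due to Sawin and Shusterman \cite{SS1,SS2}. The sum $S$ is a trace of Frobenius on the cohomology of a sheaf on $I\simeq\BA^m$, and we must show that this cohomology vanishes in degrees much above $m$.

\medskip

One translates $I$ into general position, where the vanishing follows from the Fourier transform. It remains to show that the vanishing cycles of this family, on the compactification $\BP^m$, have small support.

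\sssec{}

For squarefree $c$, the singularities of the sheaf at a root $\alpha$ of $c$ involve only the value $x(\alpha)$. A translation can then be undone locally by adjusting the few values that vanish.

\medskip

At a multiple root, the pole of the phase along $x(\alpha)=0$ involves all the Taylor coefficients of $x$ up to the multiplicity. An interval has too few parameters to adjust them.

\sssec{}

We obtain the missing parameters from symmetries. The phase is a residue,
$$W(x)=\sum_{\alpha}\Res_\alpha\frac{a\,dt}{c\,x^k},$$
and a residue does not change under a change of the local coordinate. Hence, changes of coordinate act on $x$ preserving $W$. We also use the substitutions $x^{-k}\mapsto x^{-k}+\zeta$.

\medskip

The vanishing cycles are supported on the locus $Z\subset \BP^m$ where these symmetries and the directions along $I$ fail to span everything. This locus is described by a first order differential equation, and if $c^\flat=1$ it is finite.

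\medskip

In general, the differential equation has extra solutions coming from $p$-th powers. These turn out to be critical points of a phase of the same shape, to a smaller modulus. This allows us to bound $\dim Z$ by induction.

\sssec{}

The proof of Theorem~\ref{t:pairs} is simpler. It is a weighted version of Katz's estimate \cite{Ka1}, which bounds an exponential sum through the singular locus of the leading form of the phase.

\medskip

Sawin \cite{Sa}, following an idea of Pugin, applied this estimate to the Weyl sums in Waring's problem. He bounds the singular locus by a tangent space calculation, in which logarithmic derivatives and root multiplicities modulo $p$ already appear. For model phases we use instead a Wronskian argument, of the kind familiar from the Mason--Stothers theorem.

\ssec{Plan of the paper}

\sssec{}

Sect.~\ref{s:deform} contains two general lemmas on the vanishing of cohomology. In Sect.~\ref{s:sym} we construct the symmetries of $W$, and in Sect.~\ref{s:char} we bound the dimension of $Z$.

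\sssec{}

In Sect.~\ref{s:proof} we deduce Theorem~\ref{t:main} and Corollary~\ref{c:main}. Sect.~\ref{s:pairs}, which is independent of Sects.~\ref{s:sym}--\ref{s:proof}, contains the proof of Theorem~\ref{t:pairs}. The bounds on Betti numbers are collected in Appendix~\ref{s:Betti}.

\ssec{Conventions}

\sssec{}

Geometry takes place over an algebraic closure $\BF$ of $\Fq$. We identify a finite-dimensional vector space with the corresponding affine space, and set $\dim\emptyset=-1$.

\medskip

A \emph{sheaf} is a constructible $\overline{\mathbb Q}_\ell$-sheaf placed in degree $0$, where $\ell\neq p$; we fix an isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$. We write $\CL_\psi(f)$ for the Artin--Schreier local system attached to a function $f$. A complex lies in $\pD$ if, for every $j$, its cohomology sheaf in degree $-j$ is zero or has support of dimension $\leq j$.

\sssec{} \label{sss:Deligne}

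Let $\CL$ be a rank one local system of finite order on a variety $U$ over $\Fq$, and suppose that $H^i_c(U_\BF,\CL)=0$ for $i>i_0$. By the trace formula and \cite[Th\'eor\`eme 3.3.1]{De2}, the sum of the trace function of $\CL$ over $U(\Fq)$ is bounded in absolute value by
$$q^{i_0/2}\cdot\sum_i\dim H^i_c(U_\BF,\CL).$$

\section{Vanishing of cohomology by deformation} \label{s:deform}

In this section we put the deformation method of \cite{SS1,SS2} in the form that we need.

\ssec{Passage to the special fiber}

\sssec{} \label{sss:Phi}

Let $Y$ be a variety, and $\CK$ a sheaf on $Y\times\BA^1$. Let $s$ be the coordinate on $\BA^1$. Denote by $\CK_0$ and $\CK_{\on{gen}}$ the restrictions of $\CK$ to the fiber $s=0$ and to the geometric generic fiber. Let $\Psi(\CK)$ be the nearby cycles at $s=0$, and
$$\Phi(\CK)=\on{Cone}(\CK_0\to\Psi(\CK))$$
the vanishing cycles.

\medskip

The complex $\Phi(\CK)$ is constructible. Its formation commutes with proper direct images, and with pullback along smooth maps and universal homeomorphisms. Its stalk at $y$ depends only on the restriction of $\CK$ to the henselization at $(y,0)$, viewed as a scheme over $\BA^1$. Finally, $\Phi(\CK)=0$ if $\CK$ is pulled back from $Y$, see \cite[Th.\ finitude, 2.16]{De1}.

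\begin{lem} \label{l:special}
Let $Y$ be proper of dimension $m$. Assume that $H^i(Y,\CK_{\on{gen}})=0$ for $i>m$, and that $\Phi(\CK)$ is supported on a closed subset $Z$. Then
$$H^i(Y,\CK_0)=0\quad\text{for } i>m+\dim Z+1.$$
\end{lem}

\begin{proof}
The complexes $\CK_0[m]$ and $\CK_{\on{gen}}[m]$ lie in $\pD$. Since nearby cycles are right t-exact \cite[Sect.~4.4]{BBD}, the same is true of $\Phi(\CK)[m]$.

\medskip

Its cohomology sheaf in degree $-j$ therefore has support of dimension $\leq\min(j,\dim Z)$. So it contributes to the cohomology of $Y$ only in degrees
$$\leq -j+2\min(j,\dim Z)\leq\dim Z.$$
Hence, $H^i(Y,\Phi(\CK))=0$ for $i>m+\dim Z$. We conclude by the exact sequence
$$H^{i-1}(Y,\Phi(\CK))\to H^i(Y,\CK_0)\to H^i(Y,\CK_{\on{gen}}).$$
\end{proof}

\ssec{The generic translate}

\sssec{}

Recall that the Fourier--Deligne transform is an equivalence, t-exact for the perverse t-structure \cite[Sects.~1.2--1.3]{La}.

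\medskip

Let $E$ be a vector space of dimension $n$, let $P\subset E$ be a subspace of dimension $m$, and let $\on{pr}:E\to E/P$ be the projection.

\begin{lem} \label{l:generic}
Let $\CF$ be a sheaf on $E$ such that $H^i_c(E,\CF\otimes\CL_\psi(\xi))=0$ for all $\xi\in E^*$ and $i>n$. Then there is a dense open subset of $E/P$ on which $R^i\on{pr}_!\CF=0$ for $i>m$.
\end{lem}

\begin{proof}
The Fourier transform of $R\on{pr}_!\CF[n]$ is a complex on $P^\perp$, whose stalk at $\xi$ is
$$R\Gamma_c(E,\CF\otimes\CL_\psi(\xi))[2n-m].$$
It lives in degrees $\leq-(n-m)$, and so lies in $\pD$. Hence, $R\on{pr}_!\CF[n]$ lies in $\pD$, and on a dense open subset it lives in degrees $\leq -(n-m)$.
\end{proof}

\section{The Kloosterman phase and its symmetries} \label{s:sym}

In this section we construct a family of local symmetries of the phase, and we determine the covectors that annihilate them. The assumption $p\nmid k(k+1)$ is in force until the end of Sect.~\ref{s:proof}.

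\ssec{The phase}

\sssec{}

Let $c=\prod_\alpha(t-\alpha)^{e_\alpha}\in\BF[t]$ have degree $n\geq1$. When working at a root $\alpha$, we write
$$\pi=t-\alpha,\qquad \CO=\BF[\![\pi]\!],\qquad e=e_\alpha,$$
and a prime denotes $d/d\pi$. Set
$$E=E_c:=\BF[t]/c=\prod_\alpha\CO/\pi^{e},\qquad
E^*=E_c^*:=c^{-1}\BF[t]/\BF[t]=\bigoplus_\alpha\pi^{-e}\CO/\CO.$$
These spaces are dual under the pairing
$$\langle\xi,x\rangle=\sum_\alpha\Res_\alpha(\xi x\,dt)=[t^{-1}](\xi x).$$

Each $\xi\in E^*$ has a denominator, which is a monic divisor of $c$. We call $\xi$ \emph{primitive} if its denominator is $c$.

\sssec{}

Fix a primitive $\omega\in E^*$, together with a rational function representing it. On the open subset $E^\times\subset E$ of invertible elements, define
$$W(x)=\langle\omega,x^{-k}\rangle.$$

\sssec{}

For $x\in E$ and $\xi\in E^*$, set
$$\CD(x,\xi):=x\xi'+(k+1)x'\xi-\frac{\omega'}{\omega}\,x\xi\ \in\ \bigoplus_\alpha\pi^{-e-1}\CO/\pi^{-1}\CO.$$

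This is well-defined. Indeed, $\omega'/\omega$ has at most a simple pole, so changing $x$ by an element of $\pi^e\CO$, or $\xi$ by an element of $\CO$, changes each of the three terms by an element of $\pi^{-1}\CO$.

\medskip

For non-zero representatives of $x$ and $\xi$ we have
\begin{equation} \label{e:log}
\CD(x,\xi)=x\xi\cdot\frac{\phi'}{\phi},\qquad\text{where }\phi=\frac{\xi x^{k+1}}{\omega}.
\end{equation}

Define the closed subset
$$\Lambda:=\{(x,\xi)\in E\times E^*\mid \xi x^{k+1}=0\text{ in }E^*,\ \ \CD(x,\xi)=0\}.$$
It is stable under scaling $x$ and under scaling $\xi$.

\ssec{Construction of the symmetries}

\sssec{}

The reason for introducing $\Lambda$ is the following:

\begin{prop} \label{p:sym}
Let $x_*\in E$. There exist a vector space $\Gamma$ and a map $\sigma$ to $E$ from the henselization of $\Gamma\times E$ at $(0,x_*)$, with the following properties:

\smallskip

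\noindent{\em(a)} $\sigma(0,x)=x$.

\smallskip

\noindent{\em(b)} For each root $\alpha$, the function $\sigma(\gamma,x)(\alpha)$ is a unit multiple of $x(\alpha)$.

\smallskip

\noindent{\em(c)} On the locus where $x$ is invertible, $W(\sigma(\gamma,x))-W(x)$ is a linear form in $\gamma$ alone.

\smallskip

\noindent{\em(d)} A covector $\xi$ annihilates the image of $\partial_\gamma\sigma(0,x_*):\Gamma\to E$ if and only if $(x_*,\xi)\in\Lambda$.
\end{prop}

\begin{proof}
Everything is a product over the roots, so we can assume that $c=\pi^e$. Let $\Gamma$ be the space of pairs $\gamma=(\zeta,\eta)$, where
$$\zeta\in\CO/\pi^e,\qquad \eta=\eta_1\pi+\dots+\eta_e\pi^e.$$

Let $R$ be the henselian local ring in question. Let $\tau$ be the $R$-automorphism of $R(\!(\pi)\!)$ given by $\pi\mapsto\pi+\eta$, and set
$$J:=(1+\eta')\cdot\frac{\tau(\omega)}{\omega}\in R[\![\pi]\!]^\times.$$

Since $p\nmid k$, an element of $R[\pi]/\pi^e$ that is congruent to $1$ modulo the maximal ideal of $R$ has a unique $k$-th root with the same property. So we can define
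$$\tilde x:=J^{-1/k}\,\tau(x),\qquad \sigma(\gamma,x):=\tilde x\cdot(1+\zeta \tilde x^k)^{-1/k}.$$

Properties (a) and (b) are clear from the formulas. Where $x$ is invertible, we have $\sigma^{-k}=J\tau(x^{-k})+\zeta$. Hence,
$$W(\sigma)=\Res\bigl(\tau(\omega x^{-k})(1+\eta')\,d\pi\bigr)+\langle\omega,\zeta\rangle=W(x)+\langle\omega,\zeta\rangle,$$
by the invariance of the residue. This proves (c).

\medskip

The derivative of $\sigma$ in $\gamma$ at $(0,x)$ is
$$(\zeta,\eta)\mapsto-\frac1k\,\zeta x^{k+1}+\eta x'-\frac1k\Bigl(\eta'+\eta\,\frac{\omega'}{\omega}\Bigr)x.$$
We pair this with $k\xi$, and use $\Res(\xi x\eta'\,d\pi)=-\Res((\xi x)'\eta\,d\pi)$. The result is
$$-\langle\xi x^{k+1},\zeta\rangle+\Res\bigl(\eta\,\CD(x,\xi)\,d\pi\bigr).$$
It vanishes for all $(\zeta,\eta)$ exactly when $(x,\xi)\in\Lambda$. This proves (d).
\end{proof}

\ssec{Solving the differential equation}

\sssec{}

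The set $\Lambda$ contains all pairs with $\xi x=0$. We will now see that the remaining solutions are a characteristic $p$ phenomenon, and that they depend on few parameters.

\begin{lem} \label{l:solve}
Let $(x,\xi)\in\Lambda$, and let $\alpha$ be a root at which $\xi x$ has a pole of order $l\geq1$. Lift $x$ and $\xi$ to Laurent series at $\alpha$, and set
$$j=\on{ord}_\alpha x,\qquad \nu=e+kj-l.$$

\noindent{\em(a)} We have $j+l\leq e$ and $l\leq kj$.

\smallskip

\noindent{\em(b)} The integer $\nu$ is a positive multiple of $p$.

\smallskip

\noindent{\em(c)} We have $\xi x^{k+1}=\omega\pi^\nu g$, where $g\in\CO^\times$ is congruent modulo $\pi^l$ to a polynomial in $\pi^p$.
\end{lem}

\begin{proof}
The pole of $\xi$ has order $j+l$. This is at most $e$, and it is at most $(k+1)j$ because $\xi x^{k+1}\in\CO$. This proves (a), and shows that $\nu\geq e>0$.

\medskip

The series $\phi=\xi x^{k+1}/\omega$ has order $\nu$; write $\phi=\pi^\nu g$. By \eqref{e:log}, the equation $\CD(x,\xi)=0$ says that
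$$\frac{\nu}{\pi}+\frac{g'}{g}\in\pi^{l-1}\CO.$$
Hence $p\mid\nu$ and $g'\in\pi^{l-1}\CO$, which gives (b) and (c).
\end{proof}

\sssec{}

Let us record the numerical consequences. By (a) and (b), we have $l\leq k(e-l)$ and $p\leq\nu\leq(k+1)(e-l)$. Therefore,
\begin{equation} \label{e:numerics}
(k+1)(e-1)\geq p,\qquad l\leq\frac{k}{k+1}\,e,\qquad
\Bigl\lceil\frac lp\Bigr\rceil\leq\frac{l+\nu}{p}\leq\frac{(k+1)e-kl}{p}.
\end{equation}
The first inequality says that $\alpha$ is a root of $c^\flat$.

\section{The characteristic locus} \label{s:char}

In this section we introduce the locus that will support the vanishing cycles, and we bound its dimension.

\ssec{Statement of the estimate}

\sssec{} \label{sss:datum}

Consider a quadruple $(c,\omega,x_0,m)$, where $c$ and $\omega$ are as in Sect.~\ref{s:sym}, $x_0\in\BF[t]$ and $m\geq1$. Set $V=P_m\oplus\BF$. To a point $(v,z)\in V$ we attach the polynomial
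$$x=v+zx_0.$$
The projective space $\BP(V)$ compactifies the interval $x_0+P_m$, with boundary $z=0$.

\medskip

Let $P_m^\perp\subset E^*$ be the annihilator of the image of $P_m$. Define the \emph{characteristic locus}
$$Z=Z(c,\omega,x_0,m)\subset\BP(V)$$
to be the set of $[v:z]$ for which there exists a non-zero $\xi\in P_m^\perp$ with $(x,\xi)\in\Lambda$. It is closed, being the projection of a closed subset of $\BP(V)\times\BP(P_m^\perp)$.

\begin{thm} \label{t:dim}
We have
$$\dim Z\leq\frac{(2k+1)\deg c^\flat}{p}\qquad\text{and}\qquad\dim Z\leq\frac{km}{k+1}.$$
\end{thm}

The proof will be given in Sect.~\ref{ss:dim}.

\ssec{Digression: critical points}

\sssec{}

Let $\Cr(c,\omega,x_0,m)\subset\BP(V)$ be the locus where $x$ is invertible in $E$ and
$$\omega x^{-k-1}\in P_m^\perp.$$
It is closed in the complement of the hyperplanes $x(\alpha)=0$. Its part with $z=1$ is the set of critical points of $W$ on $x_0+P_m$.

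\begin{lem} \label{l:crit}
We have $\dim\Cr(c,\omega,x_0,m)\leq\dim Z(c,\omega,x_0,m)+1$.
\end{lem}

\begin{proof}
Let $T\subset\BP(V)$ be the set of points for which there exists a non-zero $\xi\in P_m^\perp$ with
$$\xi x^{k+1}\in\BF\cdot\omega\qquad\text{and}\qquad\CD(x,\xi)=0.$$
It is closed, for the same reason as $Z$. It contains $\Cr$: take $\xi=\omega x^{-k-1}$ and use \eqref{e:log}.

\medskip

If $x$ is not invertible, then $\xi x^{k+1}$ is not primitive. So it can be a multiple of $\omega$ only if it is zero. Thus, the points of $T$ on the hyperplanes $x(\alpha)=0$ belong to $Z$.

\medskip

The closure of $\Cr$ lies in $T$, and it meets any hyperplane in dimension $\geq\dim\Cr-1$. This implies the assertion.
\end{proof}

\ssec{Proof of Theorem~\ref{t:dim}} \label{ss:dim}

\sssec{}

We argue by induction on $n=\deg c$, for all quadruples at once. Given $[v:z]\in Z$ and $\xi$ as in the definition, set
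$$D:=\gcd(x,c),\qquad c_1:=\text{the denominator of }D\xi.$$
There are finitely many possibilities for $(D,c_1)$. We fix one, and bound the dimension of the corresponding constructible subset $Z_{D,c_1}\subset Z$, which we assume to be non-empty.

\medskip

If $\deg D\geq m$, the condition $D\mid v+zx_0$ determines $v$ from $z$. So $Z_{D,c_1}$ is a point, and there is nothing to prove. From now on, assume that
$$m_1:=m-\deg D\geq1.$$

\sssec{}

Write $x_0=D\tilde x_0+\rho$ with $\deg\rho<\deg D$. Then $D\mid x$ if and only if $v+z\rho=Dv_1$ for some $v_1\in P_{m_1}$, in which case
$$x=Dx_1,\qquad x_1=v_1+z\tilde x_0.$$
In this way, $Z_{D,c_1}$ becomes a subset of $\BP(P_{m_1}\oplus\BF)$.

\sssec{}

Set $n_1=\deg c_1$. The roots of $c_1$ are exactly the points $\alpha$ at which $\xi x$ has a pole. At such a point, the integers $l$ and $j$ of Lemma~\ref{l:solve} are the multiplicities of $\alpha$ in $c_1$ and in $D$. In particular, $x_1$ is invertible modulo $c_1$, and $n_1\leq k\deg D$.

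\medskip

The space $P_m$ surjects onto $E_{c'}$ whenever $\deg c'\leq m$. So a non-zero element of $P_m^\perp$ has a denominator of degree $>m$. The denominator of $\xi$ divides $Dc_1$, and we obtain
$$m<\deg D+n_1\leq(k+1)\deg D.$$

Hence $n_1\geq 1$, and $\dim Z_{D,c_1}\leq m_1<\frac{km}{k+1}$. This proves the second inequality of the theorem.

\sssec{}

Consider now the primitive element
$$\omega_1:=D\xi\cdot x_1^{k+1}\in E_{c_1}^*.$$
Since $D\cdot P_{m_1}\subset P_m$, the element $\omega_1x_1^{-k-1}=D\xi$ annihilates $P_{m_1}$. In other words,
\begin{equation} \label{e:descent}
[v_1:z]\in\Cr(c_1,\omega_1,\tilde x_0,m_1).
\end{equation}

The element $\omega_1$ depends on our point, but it varies in a small space. By Lemma~\ref{l:solve}(c), its component at $\alpha$ is the polar part of
$$\omega\,\pi^\nu D^{-k}\cdot g.$$
The factor in front of $g$ depends only on $(\omega,D,c_1)$, and has a pole of order $l$. Modulo $\pi^l$, the series $g$ is a polynomial in $\pi^p$.

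\medskip

Thus, $\omega_1$ lies in a linear subspace $M\subset E^*_{c_1}$, depending only on $(\omega,D,c_1)$, of dimension $\sum_\alpha\lceil l_\alpha/p\rceil$.

\sssec{}

Set $n^\flat=\deg c^\flat$. Summing \eqref{e:numerics} over the roots of $c_1$ gives
$$n_1\leq\frac{k}{k+1}\,n^\flat<n,\qquad\dim M\leq\frac{(k+1)n^\flat-kn_1}{p}.$$

By the induction hypothesis and Lemma~\ref{l:crit}, each of the sets in \eqref{e:descent} has dimension at most $\frac{(2k+1)n_1}{p}+1$. These sets do not change when $\omega_1$ is scaled, so they form an algebraic family over an open subset of $\BP(M)$. Therefore,
$$\dim Z_{D,c_1}\leq(\dim M-1)+\frac{(2k+1)n_1}{p}+1\leq\frac{(k+1)(n^\flat+n_1)}{p}\leq\frac{(2k+1)n^\flat}{p}.$$
\qed

\section{Proof of Hypothesis $R^*$} \label{s:proof}

In this section we combine the above ingredients into a vanishing theorem, and deduce Theorem~\ref{t:main} and Corollary~\ref{c:main}.

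\ssec{The vanishing theorem}

\sssec{}

Let $c,a,b,\chi,x_0,m$ be as in Theorem~\ref{t:main}. Set $\omega=a/c$ and $\beta=b/c$; the element $\omega$ is primitive. Since $m\leq n$, we can regard $P_m$ as a subspace of $E$.

\medskip

The Lang isogeny attaches to $\chi$ a rank one local system $\CL_\chi$ on the group $E^\times$, defined over $\Fq$, with trace function $\chi$. Since $p\nmid r$, the character $\chi$ factors through the radical of $c$. So over $\BF$ we have
$$\CL_\chi\simeq\bigotimes_\alpha\CL_{\alpha}(x(\alpha)),$$
where each $\CL_\alpha$ is a Kummer local system of order dividing $r$.

\sssec{}

Let $\CF$ be the extension by zero to $E$ of the local system
$$\CL_\chi\otimes\CL_\psi\bigl(W(x)+\langle\beta,x\rangle\bigr)$$
on $E^\times$. Then $S$ is the sum of the trace function of $\CF$ over the $\Fq$-points of $x_0+P_m$. Let $Z$ be as in Sect.~\ref{sss:datum}.

\begin{thm} \label{t:vanishing}
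We have $H^i_c(x_0+P_m,\CF)=0$ for $i>m+\dim Z+1$.
\end{thm}

The next two subsections contain the proof.

\ssec{The complete sums}

\sssec{}

First, we check that $\CF$ satisfies the assumption of Lemma~\ref{l:generic}. This is the usual stationary phase calculation.

\begin{lem} \label{l:complete}
For any $\xi\in E^*$ and $i>n$, we have $H^i_c\bigl(E^\times,\CL_\chi\otimes\CL_\psi(W(x)+\langle\xi,x\rangle)\bigr)=0$.
\end{lem}

\begin{proof}
By the K\"unneth formula, we can assume that $c=\pi^e$. If $e=1$, we have a rank one local system on $\BG_m$ that is wildly ramified at $0$, so $H^2_c=0$.

\medskip

Let $e\geq2$, and set $f=\lfloor e/2\rfloor$. Consider the projection $(\CO/\pi^e)^\times\to(\CO/\pi^f)^\times$. Its fiber through $x$ is the affine space of elements $x(1+y)$, where
$$y=y_f\pi^f+\dots+y_{e-1}\pi^{e-1}.$$
On this fiber $\CL_\chi$ is constant. Since $3f\geq e$, the phase equals a constant plus
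$$\langle\xi x-k\omega x^{-k},y\rangle+\binom{k+1}{2}\langle\omega x^{-k},y^2\rangle.$$
The quadratic term is zero if $e=2f$, and is a non-zero multiple of $y_f^2$ if $e=2f+1$.

\medskip

The variables $y_{e-f},\dots,y_{e-1}$ enter only linearly. So the cohomology of the fiber vanishes unless
$$(\pi^e\xi)\cdot x^{k+1}\equiv k\,\pi^e\omega\pmod{\pi^f}.$$
The right-hand side is a unit and $p\nmid k+1$, so this leaves finitely many fibers.

\medskip

If $e=2f$, such a fiber has dimension $f$, and its cohomology lives in degrees $\leq e$. If $e=2f+1$, it has dimension $f+1$, but the top cohomology vanishes because of the term $y_f^2$ (note that $p$ is odd). So the cohomology again lives in degrees $\leq e$.
\end{proof}

\ssec{Local triviality of the translation}

\sssec{}

Choose $h\in E$ so that the image of $x_0+h$ in $E/P_m$ belongs to the open subset given by Lemma~\ref{l:generic}. Let $\CK$ be the sheaf on $\BP(V)\times\BA^1$ obtained by pulling back $\CF$ along
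$$([v:z],s)\mapsto \frac vz+x_0+sh,\qquad z\neq0,$$
and extending by zero.

\medskip

We have $H^i(\BP(V),\CK_0)=H^i_c(x_0+P_m,\CF)$. By the choice of $h$, the cohomology of $\CK_{\on{gen}}$ vanishes in degrees $>m$. By Lemma~\ref{l:special}, Theorem~\ref{t:vanishing} follows from the next assertion:

\begin{prop} \label{p:trivial}
The complex $\Phi(\CK)$ is supported on $Z$.
\end{prop}

\sssec{}

To prove the proposition, we can pull back along the smooth surjection $V-0\to\BP(V)$. Recall that $x=v+zx_0$, and set
$$x_s:=x+zsh\in E.$$
The pullback of $\CK$ is the extension by zero of
\begin{equation} \label{e:K}
\CL_\psi\Bigl(z^kW(x_s)+\frac{\langle\beta,x_s\rangle}{z}\Bigr)\otimes\bigotimes_\alpha\CL_\alpha\Bigl(\frac{x_s(\alpha)}{z}\Bigr)
\end{equation}
from the open subset $z\cdot\prod_\alpha x_s(\alpha)\neq0$.

\medskip

Fix a closed point $(v_*,z_*)\in V-0$ that does not lie over $Z$; we allow $z_*=0$. Let $x_*$ be its image in $E$, and let $R$ be the henselian local ring of $V\times\BA^1$ at $(v_*,z_*,0)$. Let $\Gamma$ and $\sigma$ be as in Proposition~\ref{p:sym}.

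\sssec{}

We claim that there exist $\gamma\in\Gamma\otimes R$ and $w\in P_m\otimes R$, vanishing along $s=0$, such that
\begin{equation} \label{e:absorb}
x_s=\sigma(z\gamma,\,x+zw).
\end{equation}

By Proposition~\ref{p:sym}(a), we can write $\sigma(\gamma,x)=x+\sum_i\gamma_i\,\sigma_i(\gamma,x)$, where the $\gamma_i$ are coordinates on $\Gamma$. Then \eqref{e:absorb} is obtained by multiplying by $z$ the equation
\begin{equation} \label{e:implicit}
w+\sum_i\gamma_i\,\sigma_i(z\gamma,\,x+zw)=sh.
\end{equation}

For $s=0$, equation \eqref{e:implicit} has the solution $\gamma=w=0$. At our point, the derivative of its left-hand side in $(\gamma,w)$ is
$$\Gamma\oplus P_m\to E,\qquad(\gamma,w)\mapsto\partial_\gamma\sigma(0,x_*)(\gamma)+w.$$
This map is surjective, by Proposition~\ref{p:sym}(d) and the definition of $Z$.

\medskip

Restrict $(\gamma,w)$ to a subspace on which this map is bijective. By Hensel's lemma, \eqref{e:implicit} then has a unique solution over $R$ that vanishes at the closed point. By uniqueness over $R/s$, this solution vanishes along $s=0$. This proves the claim.

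\sssec{}

Since $w$ is divisible by $s$, the formula
$$\Theta(v,z,s)=(v+zw,\,z,\,s)$$
defines an automorphism of $\Spec R$ over $\BA^1$. It carries $x$ to $x+zw$. By \eqref{e:absorb} and Proposition~\ref{p:sym}(b,c), we have:

\begin{itemize}
\item $x_s(\alpha)$ is a unit multiple of $(x+zw)(\alpha)$, for every $\alpha$;
\item $z^kW(x_s)-z^kW(x+zw)$ belongs to $R$.
\end{itemize}

In addition,
$$\frac{\langle\beta,x_s\rangle}{z}-\frac{\langle\beta,x+zw\rangle}{z}=\langle\beta,sh-w\rangle\in R.$$

The ring $R$ is strictly henselian. So Artin--Schreier local systems attached to elements of $R$, and Kummer local systems attached to units of $R$, are trivial. From \eqref{e:K} we obtain that over $\Spec R$ the sheaf $\CK$ is isomorphic to the pullback under $\Theta$ of the constant family with fiber $\CK_0$.

\medskip

Hence, the stalk of $\Phi(\CK)$ at $(v_*,z_*)$ vanishes. This proves Proposition~\ref{p:trivial}, and with it Theorem~\ref{t:vanishing}. \qed

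\ssec{From cohomology to sums}

\sssec{Proof of Theorem~\ref{t:main}}

Consider the variety
$$U=\{(v,y)\in P_m\times E\mid(x_0+v)\,y^r=1\}\subset\BA^{m+n}.$$
It is cut out by $n$ equations of degree $\leq r+1$. It is a finite \'etale cover of $(x_0+P_m)\cap E^\times$, on which $\CL_\chi$ becomes trivial.

\medskip

Hence, $H^i_c(x_0+P_m,\CF)$ is a direct summand of
$$H^i_c\bigl(U,\CL_\psi(\langle\omega,y^{rk}\rangle+\langle\beta,x_0+v\rangle)\bigr).$$
All the degrees involved are $\leq rk+1$. By \eqref{e:Katz}, the total dimension of the cohomology is at most
$$3(rk+3)^{m+2n}\leq3(rk+3)^{3n}.$$

By Sect.~\ref{sss:Deligne} and Theorem~\ref{t:vanishing}, we obtain
$$|S|\leq3(rk+3)^{3n}\,q^{(m+1+\dim Z)/2}.$$
It remains to apply Theorem~\ref{t:dim}. \qed

\sssec{Proof of Corollary~\ref{c:main}}

Set $g=(a,c)$, $c'=c/g$ and $a'=a/g$. Let $\rho$ be the product of the primes that divide $c$ but not $c'$; we have $\rho\mid g$. Set
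$$m'=\min(m-\deg\rho,\ \deg c').$$
Since $m\leq n$, we have $m-m'\leq\deg g$. If $m'\leq0$, then $|I|\leq|g|$, and the trivial bound suffices.

\medskip

Otherwise, cut $I$ into $q^{m-m'}$ progressions $\{x_1+\rho v\mid v\in P_{m'}\}$. We can discard those with $(x_1,\rho)\neq 1$. On each of the others:

\begin{itemize}
\item $\chi$ is a constant times a character modulo $c'$ of order dividing $r$;
\item $x\equiv\rho\,(\bar\rho x_1+v)$ modulo $c'$;
\item $\be(bx/c)$ is a constant times $\be(b'v/c')$ for some $b'$, because $m'\leq\deg c'$.
\end{itemize}

So, up to a factor of absolute value $1$, the sum over the progression is of the type considered in Theorem~\ref{t:main}, with modulus $c'$, coefficient $a'\bar\rho^{\,k}$ and interval $\bar\rho x_1+P_{m'}$. It is bounded by $3q^{1/2}q^{m'/2}|c|^\eps$. Adding up, we obtain
$$|S|\leq3q^{1/2}\,q^{m/2}\,|c|^\eps\,q^{(m-m')/2}\leq 3q^{1/2}\,|I|^{1/2}\,|c|^\eps\,|g|^{1/2}.$$
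\qed

\section{Exponent pairs} \label{s:pairs}

In this section we prove Theorem~\ref{t:pairs}. We keep the notation of Sect.~\ref{sss:model}.

\ssec{The leading form}

\sssec{}

Give the variable $v_i$ weight $i$, and write $f=\sum_j u^jf_j(y)$. We have $\be(F(x))=\psi(W(v))$, where now
$$W(v):=[u^d]f(u,y)=\sum_j\,[u^{d-j}]f_j(y).$$
The $j$-th term is a weighted homogeneous polynomial of degree $d-j$.

\medskip

Let $W_0$ be the term of degree $d$. Setting $X=1+v_1u+\dots+v_mu^m$, we have
\begin{equation} \label{e:partials}
\frac{\partial W_0}{\partial v_i}=\lambda\cdot[u^{d-i}]X^{-\theta},\qquad1\leq i\leq m.
\end{equation}

\sssec{}

The characteristic function of $I$ is an average of functions of the form $\psi(\text{affine function of }v)$. Since $d>m$, adding an affine function to $W$ does not change $W_0$.

\medskip

So it suffices to bound the sum of $\psi(W(v))$ over all $v\in\Fq^m$, for an arbitrary polynomial $W$ of weighted degree $\leq d$ whose part of degree $d$ satisfies \eqref{e:partials}.

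\sssec{}

Let $\Sigma\subset\BA^m$ be the locus where $dW_0=0$. It is a weighted cone containing the origin.

\begin{lem} \label{l:Wronskian}
We have $\dim\Sigma\leq Hd/p$.
\end{lem}

\begin{proof}
Let $v\in\Sigma$. By \eqref{e:partials}, there is a polynomial $Q(u)$ of degree $<d-m$ with $X^{-\theta}\equiv Q\pmod{u^d}$. Therefore,
$$\theta_1X'Q+\theta_2XQ'\equiv0\pmod{u^{d-1}}.$$
The left-hand side has degree $\leq d-2$, so it vanishes identically.

\medskip

It follows that the non-zero polynomial $X^{\theta_1}Q^{\theta_2}$ has zero derivative, and hence is a $p$-th power. Its degree is less than $Hd$. So $X$ has at most $Hd/p$ distinct roots. Since $X(0)=1$, the polynomial $X$ is determined by its roots and their multiplicities.
\end{proof}

\ssec{Vanishing of cohomology}

\sssec{}

In view of Sect.~\ref{sss:Deligne} and Lemmas~\ref{l:Wronskian} and~\ref{l:Betti}, Theorem~\ref{t:pairs} follows from the next assertion:

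\begin{prop} \label{p:weighted}
We have $H^i_c(\BA^m,\CL_\psi(W))=0$ for $i>m+\dim\Sigma$.
\end{prop}

\sssec{}

The Fourier transform of $\CL_\psi(W)[m]$ is perverse. Hence, the linear forms $\xi$ for which $H^i_c(\BA^m,\CL_\psi(W+\xi))=0$ for $i>m$ contain a dense open subset. Choose $\xi$ in this open subset.

\medskip

Let $Y=\BP(1,2,\dots,m,1)$ be the weighted projective space with coordinates $(v_1,\dots,v_m,z)$. It contains $\BA^m$ as the locus $z\neq0$. Let $\CK$ be the extension by zero of $\CL_\psi(W+s\xi)$ to $Y\times\BA^1$.

\medskip

Let $Z\subset\{z=0\}$ be the image of $\Sigma-0$, so that $\dim Z=\dim\Sigma-1$. By Lemma~\ref{l:special}, it suffices to show that $\Phi(\CK)$ is supported on $Z$.

\sssec{}

Consider first the pullback of $\CK$ to the cone $C=\BA^{m+1}-0$. It is the extension by zero of $\CL_\psi(G/z^d)$, where
$$G(v,z,s)=z^d\cdot(W+s\xi)\Bigl(\frac{v_1}{z},\dots,\frac{v_m}{z^m}\Bigr).$$
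This is a polynomial, congruent to $W_0$ modulo $z$.

\medskip

Where $z\neq0$, the sheaf is lisse. At a point with $z=0$ and $v\notin\Sigma$, the map $(G,z,s)$ to $\BA^2\times\BA^1$ is smooth, and our sheaf is the pullback along this map of a family that is constant in $s$. In both cases the vanishing cycles are zero.

\sssec{}

It remains to descend to $Y$. This requires an argument, since $C\to Y$ is not smooth and some weights may be divisible by $p$.

\medskip

Let $C_i\subset C$ be the slice $v_i=1$. The action map $\BG_m\times C_i\to\{v_i\neq0\}\subset C$ is a base change of the $i$-th power map of $\BG_m$. So it is a composite of an \'etale map and a universal homeomorphism. By Sect.~\ref{sss:Phi}, the vanishing cycles of the pullback of $\CK$ to $C_i$ are supported over $Z$.

\medskip

The map $g:C_i\to\{v_i\neq0\}\subset Y$ is finite and surjective, and the group $\mu_i(\BF)$ acts transitively on its geometric fibers. Hence, over this chart, $\CK$ is the direct summand of invariants in $g_*g^*\CK$. Since $\Phi$ commutes with $g_*$, we conclude that $\Phi(\CK)$ is supported on $Z$.

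\medskip

This proves Proposition~\ref{p:weighted}, and with it Theorem~\ref{t:pairs}. \qed

\appendix

\section{Bounds on Betti numbers} \label{s:Betti}

\ssec{Two known estimates}

\sssec{}

Let $U\subset\BA^N$ be cut out by $N'$ polynomials of degree $\leq\delta$ over a finite field, and let $f$ be a polynomial of degree $\leq\delta$. By \cite[Theorem 12]{Ka2},
\begin{equation} \label{e:Katz}
\sum_i\dim H^i_c(U,\CL_\psi(f))\leq3(\delta+2)^{N+N'}.
\end{equation}

\sssec{}

For a lattice polytope $\Delta$ containing $0$, let $\on{vol}(\Delta)$ be $(\dim\Delta)!$ times its volume with respect to the lattice in its linear span. The Newton polytope of a Laurent polynomial is the convex hull of $0$ and its exponents.

\medskip

Let $f$ be a Laurent polynomial on $\BG_m^N$ whose Newton polytope $\Delta$ has dimension $N$. By \cite[Sect.~1.3]{WZ},
\begin{equation} \label{e:WZ}
\sum_i\dim H^i_c(\BG_m^N,\CL_\psi(f))\leq2^N\on{vol}(\Delta).
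\end{equation}

The same inequality holds when $\dim\Delta<N$: in this case $f$ is pulled back from a direct factor of the torus of dimension $\dim\Delta$, and we apply the K\"unneth formula.

\ssec{Polynomials of bounded weighted degree}

\sssec{}

As before, we give $v_i$ weight $i$.

\begin{lem} \label{l:Betti}
Let $W\in\Fq[v_1,\dots,v_m]$ have weighted degree $\leq d$, where $d\geq m$. Then
$$\sum_i\dim H^i_c(\BA^m,\CL_\psi(W))\leq\binom{2d+m}{m}.$$
\end{lem}

\begin{proof}
Stratify $\BA^m$ by the coordinate tori $\BG_m^J$, for $J\subset\{1,\dots,m\}$. The Newton polytope $\Delta$ of the restriction of $W$ to $\BG_m^J$ lies in the simplex
$$\Bigl\{(w_i)\in\mathbb R_{\geq0}^J\ \Big|\ \sum_i i\,w_i\leq d\Bigr\},$$
which also contains the unit vectors.

\medskip

Adjoining to $\Delta$ a unit vector outside its span produces a pyramid over $\Delta$, and does not decrease $\on{vol}$. Repeating this, we arrive at a polytope of full dimension inside the simplex. Hence, $\on{vol}(\Delta)\leq\prod_{i\in J}\frac di$.

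\medskip

By \eqref{e:WZ}, the total dimension of the cohomology is at most
$$\sum_J\prod_{i\in J}\frac{2d}{i}=\prod_{i=1}^m\Bigl(1+\frac{2d}{i}\Bigr)=\binom{2d+m}{m}.$$
\end{proof}

\begin{thebibliography}{BBD}

\bibitem[Ba]{Ba} S.~Baier, \emph{The large sieve for square moduli under Hypothesis $R^*$}, arXiv:2609.21195.

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque {\bf 100} (1982).

\bibitem[De1]{De1} P.~Deligne, \emph{Cohomologie \'etale} (SGA $4\frac12$), Lecture Notes in Math. {\bf 569} (1977).

\bibitem[De2]{De2} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES {\bf 52} (1980), 137--252.

\bibitem[Fo]{Fo} \'E.~Fouvry, \emph{On the size of the fundamental solution of the Pell equation}, J. reine angew. Math. {\bf 717} (2016), 1--33.

\bibitem[FI]{FI} J.~Friedlander and H.~Iwaniec, \emph{On the distribution of the sequence $n^2\theta$ (mod 1)}, Canad. J. Math. {\bf 39} (1987), 338--344.

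\bibitem[GK]{GK} S.~W.~Graham and G.~Kolesnik, \emph{Van der Corput's method of exponential sums}, London Math. Soc. Lecture Note Series {\bf 126} (1991).

\bibitem[HB]{HB} D.~R.~Heath-Brown, \emph{The largest prime factor of $X^3+2$}, Proc. London Math. Soc. {\bf 82} (2001), 554--596.

\bibitem[Ho1]{Ho1} C.~Hooley, \emph{On the Brun--Titchmarsh theorem}, J. reine angew. Math. {\bf 255} (1972), 60--79.

\bibitem[Ho2]{Ho2} C.~Hooley, \emph{On the greatest prime factor of a cubic polynomial}, J. reine angew. Math. {\bf 303/304} (1978), 21--50.

\bibitem[Ka1]{Ka1} N.~Katz, \emph{Estimates for ``singular'' exponential sums}, Int. Math. Res. Not. (1999), 875--899.

\bibitem[Ka2]{Ka2} N.~Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. {\bf 7} (2001), 29--44.

\bibitem[Ko]{Ko} M.~A.~Korolev, \emph{Short Kloosterman sums to powerful modulus}, arXiv:1604.02300.

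\bibitem[La]{La} G.~Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES {\bf 65} (1987), 131--210.

\bibitem[Mo]{Mo} H.~L.~Montgomery, \emph{Ten lectures on the interface between analytic number theory and harmonic analysis}, CBMS Regional Conference Series {\bf 84} (1994).

\bibitem[Sa]{Sa} W.~Sawin, \emph{The asymptotic in Waring's problem over function fields via a singular locus in the circle method}, arXiv:2412.14053.

\bibitem[SS1]{SS1} W.~Sawin and M.~Shusterman, \emph{On the Chowla and twin primes conjectures over $\Fq[T]$}, Ann. of Math. {\bf 196} (2022), 457--506.

\bibitem[SS2]{SS2} W.~Sawin and M.~Shusterman, \emph{Short sums of trace functions over function fields and their applications}, arXiv:2512.24080.

\bibitem[WZ]{WZ} D.~Wan and D.~Zhang, \emph{Betti number bounds for varieties and exponential sums}, arXiv:2501.12623.

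\end{thebibliography}

\end{document}
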